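\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,enumerate}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Res}{\mathcal{R}}
\newcommand{\db}{\bar\partial}
\newcommand{\eps}{\varepsilon}

\subjclass[2020]{47A16, 47B20}
\keywords{Cyclic vector, hyponormal operator, weighted shift, local resolvent}

\begin{document}

\title{Cyclicity of adjoints of hyponormal operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the adjoint of every pure hyponormal operator on a separable complex Hilbert space is cyclic, which settles the hyponormal case of a problem of Deddens and Wogen. The proof maps shifts with many branches, acting on $\ell^1$-sums, into the given operator. It applies to any operator on a space of type $2$ for which the vectors with a square integrable local resolvent are dense. We deduce the multiplicity of the adjoint of every hyponormal, $M$-hyponormal or $p$-hyponormal operator. In the pure case, we also obtain vectors that are cyclic for all non-constant polynomials of the adjoint at once.
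\end{abstract}

\maketitle

\section{Introduction}

Many of the basic examples in Linear Dynamics are adjoints of hyponormal operators: this is the case for the backward shift and for the adjoints of multipliers on the Hardy and Bergman spaces. These operators tend to have cyclic vectors even when they look too large for it. For instance, the forward shift of multiplicity two is not cyclic, while the backward shift is cyclic even with infinite multiplicity.

All Banach spaces in this paper are complex and separable. We will use the following notions.

\begin{definition}
Let $X$ be a Banach space, $H\neq\{0\}$ a Hilbert space, $S\in L(X)$ and $T\in L(H)$.
\begin{enumerate}
\item A vector $x$ is cyclic for $S$ if the closure $[x]_S$ of $\{p(S)x:p\in\C[z]\}$ is $X$. The multiplicity $m(S)$ is the least number of vectors whose orbits span a dense subspace.
\item $T$ is hyponormal if $T^*T\ge TT^*$, and $p$-hyponormal ($p>0$) if $(T^*T)^p\ge (TT^*)^p$.
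\item $T$ is $M$-hyponormal if $\|(T-z)^*x\|\le M\|(T-z)x\|$ for all $z\in\C$ and $x\in H$.
\item $T$ is dominant if $\operatorname{ran}(T-z)\subset\operatorname{ran}(T-z)^*$ for all $z\in\C$.
\item The normal part of $T$ is its restriction to the largest reducing subspace on which it is normal. If this subspace is $\{0\}$, then $T$ is pure.
\end{enumerate}
\end{definition}

We refer to \cite{Cl,MaPu} for hyponormal operators and to \cite{GrPe} for Linear Dynamics.

Bram \cite{Br} showed that a normal operator is cyclic exactly when it is unitarily equivalent to the multiplication $N_\mu$ by $z$ on $L^2(\mu)$, for some compactly supported finite measure $\mu$. In the 1970s, Deddens and Wogen asked whether every pure subnormal operator has a cyclic adjoint, and the same problem was raised for hyponormal operators (see \cite{Wo,ClRo,Fe}). Wogen \cite{Wo} proved that the adjoints of the non-scalar analytic Toeplitz operators have a common cyclic vector. Clancey and Rogers \cite{ClRo} gave a positive answer for pure hyponormal operators whose approximate point spectrum has zero area. The subnormal case was solved by Feldman \cite{Fe} in 1999. Feldman, Miller and Miller \cite{FMM} then characterized the hyponormal operators with a hypercyclic or supercyclic adjoint. To our knowledge, the problem of cyclicity has remained open. It is the first of the three questions that we answer.

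\begin{question}\label{q1}
Is the adjoint of a pure hyponormal operator always cyclic?
\end{question}
\begin{question}\label{q2}
What is the multiplicity of $T^*$ when $T$ is not pure? How far can hyponormality be weakened?
\end{question}
\begin{question}\label{q3}
If $T$ is pure and hyponormal, can one vector be cyclic for $f(T^*)$ for every non-constant polynomial $f$?
\end{question}

Our construction has points in common with the work of Menet and Papathanasiou \cite{MePa} on shifts acting on sums of Banach spaces. They transfer properties from a shift on an $\ell^1$-sum to an arbitrary operator through the map that adds up the coordinates \cite[Proposition~3.9]{MePa}. They also use shifts on trees and graphs with many branches, so that each approximation can be performed on a branch of its own \cite[Proposition~3.10 and Theorem~4.3]{MePa}. Both ideas have analogues below. Here the operator is given, so the branches have to be found inside it.

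In Section~\ref{branches}, we attach a branch to each disc of the plane and observe that polynomials act independently on branches attached to disjoint discs. Suppose that a vector is a sum of pieces carried by small discs, and that the sum of the squared norms of the pieces is small. Then a sparse random choice of pieces is enough to recover the vector approximately. Different vectors can thus be given different branches, and this leads to a criterion for cyclicity.

In Section~\ref{hypo}, we obtain such pieces from square integrable local resolvents. We deduce that \textbf{every pure hyponormal operator has a cyclic adjoint}, with no assumption on its spectrum or on its self-commutator. More generally, if $T$ is $M$-hyponormal or $p$-hyponormal with normal part $N$, then $m(T^*)=\max\{1,m(N)\}$. The situation for pure operators is summarized below, each class being contained in the next one.
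\[
\begin{array}{c|cccc}
T\text{ pure and}&\text{subnormal}&\text{hyponormal}&M\text{-hyponormal}&\text{dominant}\\ \hline
T^*\text{ always cyclic}&\text{yes \cite{Fe}}&\text{yes}&\text{yes}&\text{no}
\end{array}
\]

In Section~\ref{common}, a quantitative form of the same argument gives a positive answer to Question~\ref{q3}.

\section{Shifts with several branches and cyclicity}\label{branches}

We denote by $\Delta(\lambda,r)$ the closed disc with center $\lambda$ and radius $r>0$, and we let $\G=\mathbb{Z}+i\mathbb{Z}$. For any $\delta>0$, a point of the plane belongs to at most $9$ of the discs $\Delta(\delta j,\delta)$, $j\in\G$. Given $S\in L(X)$ and $\Delta=\Delta(\lambda,r)$, we consider the subspace
\[X_S(\Delta)=\Big\{x\in X:\ \sup_{n\ge0}r^{-n}\|(S-\lambda)^nx\|<\infty\Big\}.\]

Let $J$ be a finite set, $\Delta_j=\Delta(\lambda_j,r_j)$ and $x_j\in X_S(\Delta_j)$ for $j\in J$. On the space $\ell^1$ with canonical basis $(e_{j,n})_{j\in J,n\ge0}$, we define
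\[We_{j,n}=\lambda_je_{j,n}+r_je_{j,n+1}.\]
This is a weighted shift on a graph having one branch for each $j$ and a loop at each vertex. Its restriction $W_j$ to the $j$-th branch has its spectrum in $\Delta_j$. The summation map
\[\Phi\Big(\sum_{j,n}a_{j,n}e_{j,n}\Big)=\sum_{j,n}a_{j,n}\,r_j^{-n}(S-\lambda_j)^nx_j\]
is bounded from $\ell^1$ to $X$, and it satisfies
\begin{equation}\label{conj}
\Phi W=S\Phi\quad\text{and}\quad\Phi e_{j,0}=x_j.
\end{equation}

We will use the following consequence of Janiszewski's theorem: a finite union of pairwise disjoint compact subsets of $\C$ separates two points of the Riemann sphere only if one of these sets does.

\begin{prop}\label{runge}
Let $J$ be finite and $x_j\in X_S(\Delta_j)$ for $j\in J$.
\begin{enumerate}[\upshape (1)]
\item If $\Delta_{j_0}$ lies in the unbounded component of $\C\setminus\bigcup_{j\ne j_0}\Delta_j$, there are polynomials $p_n$ such that $p_n(S)x_{j_0}\to x_{j_0}$ and $p_n(S)x_j\to0$ for $j\neq j_0$.
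\item If the discs $\Delta_j$ are pairwise disjoint, then for any scalars $c_j$ there are polynomials $p_n$ such that $p_n(S)x_j\to c_jx_j$ for all $j\in J$.
\item If a polynomial $f$ maps $\Delta_j$ into the interior of a closed disc $\Delta'$, then $x_j\in X_{f(S)}(\Delta')$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) Let $K$ be the complement of the unbounded component in question. The compact sets $K$ and $\Delta_{j_0}$ are disjoint and their union has a connected complement. By Runge's theorem, there are polynomials $p_n$ tending uniformly to $1$ on a neighbourhood of $\Delta_{j_0}$ and to $0$ on a neighbourhood of $K$. The Riesz functional calculus gives $p_n(W_{j_0})\to I$ and $p_n(W_j)\to0$ for $j\ne j_0$. We conclude by \eqref{conj}.

(2) We apply (1) to each index and take a linear combination.

(3) If $\Delta'=\Delta(\lambda',r')$, the spectral radius of $f(W_j)-\lambda'$ is smaller than $r'$, and we use \eqref{conj} again.
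\end{proof}

In general, the pieces into which a vector can be cut are carried by overlapping discs, and different vectors need the same discs. The next property will allow us to discard most of the pieces.

\begin{definition}
A vector $x$ is \emph{diffuse} for $S$ if, for every $\delta>0$, it can be written as a finite sum $x=\sum_{j\in\G}x_j^\delta$ with $x_j^\delta\in X_S(\Delta(\delta j,\delta))$, in such a way that
\[\lim_{\delta\to0}\sum_{j\in\G}\|x_j^\delta\|^2=0.\]
The operator $S$ is \emph{diffuse} if its diffuse vectors are dense.
\end{definition}

Recall that $X$ has type $2$ if there is a constant $\tau$ such that $\E\|\sum\pm x_j\|^2\le\tau^2\sum\|x_j\|^2$ for all finite families, the signs being independent and uniform. This holds in any Hilbert space. By symmetrization, we then have
\begin{equation}\label{type}
\E\Big\|\sum_j\zeta_jx_j\Big\|^2\le4\tau^2\sum_j\E(\zeta_j^2)\,\|x_j\|^2
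\end{equation}
for independent centered real random variables $\zeta_j$. The following sampling argument is in the spirit of Maurey's empirical method \cite{Pi}.

\begin{prop}\label{select}
Let $X$ have type $2$ and let $x^{(1)},\dots,x^{(m)}$ be diffuse vectors for $S\in L(X)$. Let $\mu$ be a finite positive Borel measure on $\C$ and $\eps>0$. There exist disjoint finite sets $J_1,\dots,J_m$, pairwise disjoint closed discs $\Delta_j$ and vectors $w_j\in X_S(\Delta_j)$, for $j\in J_1\cup\dots\cup J_m$, such that
\[\mu\Big(\bigcup_j\Delta_j\Big)<\eps\quad\text{and}\quad\Big\|x^{(s)}-\sum_{j\in J_s}w_j\Big\|<\eps\quad\text{for }1\le s\le m.\]
\end{prop}
\begin{proof}
We fix $0<\theta<1/m$ such that $9m\theta\mu(\C)<\eps/2$. Let $(\xi_j)_{j\in\G}$ be independent random variables taking each of the values $1,\dots,m$ with probability $\theta$, and the value $0$ otherwise. We let $\eta_{s,j}=1$ if $\xi_j=s$ and $\xi_{j'}=0$ for the twelve indices $j'$ with $0<|j'-j|\le2$, and we let $\eta_{s,j}=0$ otherwise. Thus $\E\eta_{s,j}=q:=\theta(1-m\theta)^{12}$.

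Given $\delta>0$, let $x^{(s)}=\sum_jx_j^{(s)}$ be the decompositions at scale $\delta$. We set
\[J_s=\{j:\eta_{s,j}=1,\ x^{(s)}_j\neq0\},\qquad\Delta_j=\Delta(\delta j,\delta),\qquad w_j=q^{-1}x_j^{(s)}\quad(j\in J_s).\]
The sets $J_s$ are finite and disjoint. Two distinct elements of their union $J$ are at distance greater than $2$, so the corresponding discs are disjoint. Moreover,
\[\E\,\mu\Big(\bigcup_{j\in J}\Delta_j\Big)\le m\theta\sum_{j\in\G}\mu(\Delta_j)\le9m\theta\mu(\C)<\frac{\eps}{2}.\]

For fixed $s$, the variables $\eta_{s,j}$ are independent when $j$ runs through one of the $25$ classes modulo $5\G$, since they depend on disjoint sets of variables $\xi_{j'}$. By applying \eqref{type} in each class, we get
\[\E\Big\|x^{(s)}-\sum_{j\in J_s}w_j\Big\|^2=\E\Big\|\sum_{j\in\G}\Big(1-\frac{\eta_{s,j}}{q}\Big)x_j^{(s)}\Big\|^2\le\frac{100\tau^2}{q}\sum_{j\in\G}\|x_j^{(s)}\|^2.\]
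Since $q$ does not depend on $\delta$, this tends to $0$ with $\delta$. For $\delta$ small, the sum of the $m+1$ quantities in the statement therefore has expectation less than $\eps$, and some outcome has the required properties.
\end{proof}

We can now state our criterion. A sequence of operators $(R_n)$ is called mixing if, for all non-empty open sets $U$ and $V$, we have $R_nU\cap V\ne\emptyset$ for all large $n$.

\begin{theorem}\label{criterion}
Let $S$ be a diffuse operator on a space $X$ of type $2$.
\begin{enumerate}[\upshape (1)]
\item For every compactly supported finite positive measure $\mu$, the cyclic vectors of $N_\mu\oplus S$ form a dense $G_\delta$ subset of $L^2(\mu)\oplus X$. The cases $\mu=0$ and $X=\{0\}$ are allowed.
\item There are polynomials $p_n$ such that $(p_n(S))$ is mixing.
\end{enumerate}
\end{theorem}
\begin{proof}
(1) Let $R=N_\mu\oplus S$. If $(V_l)$ is a countable basis of non-empty open sets, the set of cyclic vectors is $\bigcap_l\bigcup_{p\in\C[z]}p(R)^{-1}(V_l)$. By Baire's theorem, it suffices to find, for any non-empty open sets $U$ and $V$, a polynomial $p$ with $p(R)U\cap V\ne\emptyset$.

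We choose $(u,x)\in U$ such that $u$ and $1/u$ are bounded and $x$ is diffuse. We then choose $(gu,y)\in V$ such that $g$ is continuous with compact support and $y$ is diffuse. Let $\eps>0$. Proposition~\ref{select} gives disjoint closed discs $\Delta_j$, whose union $E$ satisfies $\mu(E)<\eps$, and vectors
\[x'=\sum_{j\in J_1}w_j,\qquad y'=\sum_{j\in J_2}w_j\]
with $w_j\in X_S(\Delta_j)$, $\|x-x'\|<\eps$ and $\|y-y'\|<\eps$.

By the Vitali covering theorem for Radon measures \cite[Theorem~2.8]{Ma}, the open set $\C\setminus E$ is, up to a $\mu$-null set, a countable disjoint union of closed discs whose radii are as small as we wish. There are thus finitely many disjoint closed discs $\Delta'_l\subset\C\setminus E$, with centers $\lambda_l$, such that $|g-g(\lambda_l)|<\eps$ on $\Delta'_l$ and $\mu(\C\setminus\bigcup_l\Delta'_l)<2\eps$. Let $u_l=u\mathbf 1_{\Delta'_l}$.

We have $(u_l,0)\in X_R(\Delta'_l)$ and $(0,w_j)\in X_R(\Delta_j)$. We apply Proposition~\ref{runge}(2) to $R$, with the scalar $g(\lambda_l)$ for $\Delta'_l$, the scalar $0$ for $j\in J_1$ and the scalar $1/\eps$ for $j\in J_2$. This gives polynomials $p_n$ such that $p_n(R)a_\eps\to b_\eps$, where
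\[a_\eps=\Big(\sum_lu_l,\ x'+\eps y'\Big)\quad\text{and}\quad b_\eps=\Big(\sum_lg(\lambda_l)u_l,\ y'\Big).\]
As $\eps\to0$, we have $a_\eps\to(u,x)$ and $b_\eps\to(gu,y)$. Hence $a_\eps\in U$ and $b_\eps\in V$ for $\eps$ small, and then $p_n(R)a_\eps\in V$ for $n$ large.

(2) Let $(x^{(s)})_{s\ge1}$ be a dense sequence of diffuse vectors. For each $n$, we apply Proposition~\ref{select} to the list in which each of $x^{(1)},\dots,x^{(n)}$ appears twice, and then Proposition~\ref{runge}(2). We obtain a polynomial $p_n$ and, for $s\le n$, vectors $a_{n,s}$ and $b_{n,s}$ within $1/n$ of $x^{(s)}$ such that
\[\|p_n(S)a_{n,s}\|<1/n\quad\text{and}\quad\|p_n(S)b_{n,s}-nb_{n,s}\|<1.\]
For all $s$ and $t$, the vectors $a_{n,s}+b_{n,t}/n$ tend to $x^{(s)}$, and their images under $p_n(S)$ tend to $x^{(t)}$.
\end{proof}

Notice that for $X=\{0\}$, the first assertion gives the cyclicity of $N_\mu$, due to Bram.

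\section{Local resolvents and hyponormality}\label{hypo}

In this section, we give a sufficient condition for a vector to be diffuse and we check it for adjoints of pure hyponormal operators. We then show by examples that our assumptions cannot be relaxed.

\subsection{Square integrable local resolvents}

We denote by $dA$ the area measure and by $|E|$ the area of a set $E$. Given $S\in L(X)$, let $\Res(S)$ be the subspace of those $x\in X$ for which there exists $k\in L^2_{\mathrm{loc}}(\C,dA;X)$ with
\[(S-z)k(z)=x\quad\text{for almost every }z\in\C.\]
No analyticity is required of $k$. For each $x\in\Res(S)$, we fix such a function $k$ and we let
\[x_\varphi=\frac1\pi\int\db\varphi(z)\,k(z)\,dA(z),\qquad\varphi\in C_c^\infty(\C).\]
We will cut $x$ into pieces by means of a partition of unity, as in Vitushkin's localization scheme \cite{Vi}. To this end, we fix a smooth function $\psi\ge0$, with compact support in the open unit disc, such that $\sum_{j\in\G}\psi(z-j)=1$ for all $z$.

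\begin{prop}\label{diffuse}
Let $S\in L(X)$, and let $f$ be holomorphic on an open set $\Omega\supset\sigma(S)$ and non-constant on each component of $\Omega$. Then every $x\in\Res(S)$ is diffuse for $f(S)$. In particular, it is diffuse for $S$.
\end{prop}
\begin{proof}
The function $(f(w)-f(z))/(w-z)$ is holomorphic on $\Omega\times\Omega$. There is thus a holomorphic map $G:\Omega\to L(X)$ with $f(S)-f(z)=G(z)(S-z)$, so that $f(S)k(z)=f(z)k(z)+G(z)x$ almost everywhere in $\Omega$. For $\varphi\in C_c^\infty(\Omega)$, an integration by parts gives $\int\db\varphi(z)\,G(z)x\,dA=0$. Therefore
\begin{equation}\label{module}
f(S)x_\varphi=x_{f\varphi}.
\end{equation}
We fix $\chi\in C_c^\infty(\Omega)$ with $0\le\chi\le1$ and $\chi=1$ near $\sigma(S)$, and we denote its support by $K$. We have $k(z)=(S-z)^{-1}x$ almost everywhere outside $\sigma(S)$, so the Cauchy--Green form of the Riesz calculus gives
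\begin{equation}\label{total}
x_\chi=\frac1\pi\int\db\chi(z)\,(S-z)^{-1}x\,dA(z)=x.
\end{equation}

Let $\delta>0$. For $j\in\G$, we set
\[\varphi_j=\chi\cdot\psi(f/\delta-j),\qquad x_j^\delta=x_{\varphi_j},\qquad E_j=\{z\in K:|f(z)-\delta j|\le\delta\}.\]
The function $\varphi_j$ is supported in $E_j$. Only finitely many $\varphi_j$ are non-zero and their sum is $\chi$, so that $x=\sum_jx_j^\delta$. By \eqref{module},
\[(f(S)-\delta j)^nx_j^\delta=\frac1\pi\int_{E_j}(f-\delta j)^n\,\db\varphi_j\,k\,dA,\]
which shows that $x_j^\delta\in X_{f(S)}(\Delta(\delta j,\delta))$.

It remains to estimate the norms. Since $K$ is compact and $f$ is nowhere locally constant, there is an integer $\nu$ such that $f$ takes each value at most $\nu$ times on $K$. We have
\[\db\varphi_j=\db\chi\cdot\psi(f/\delta-j)+\chi\cdot\delta^{-1}\overline{f'}\cdot(\db\psi)(f/\delta-j).\]
The Jacobian of $f/\delta-j$ is $|f'|^2/\delta^2$, so a change of variables yields
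\[\|\db\varphi_j\|_{L^2}\le C:=\|\db\chi\|_{L^2}+\sqrt\nu\,\|\db\psi\|_{L^2}.\]
The important point is that $C$ depends neither on $j$ nor on $\delta$.

Let $\eps>0$ and choose $h\in C_c^\infty(\C;X)$ with $\|k-h\|_{L^2(K)}<\eps$. We can write
\[\pi x_j^\delta=\int\db\varphi_j\,(k-h)\,dA-\int\varphi_j\,\db h\,dA,\]
and thus $\pi\|x_j^\delta\|\le C\|k-h\|_{L^2(E_j)}+\|\db h\|_\infty|E_j|$. Each point belongs to at most $9$ of the sets $E_j$. It follows that
\[\pi\Big(\sum_j\|x_j^\delta\|^2\Big)^{1/2}\le3C\eps+3\|\db h\|_\infty\Big(|K|\max_j|E_j|\Big)^{1/2}.\]
The image under $f$ of the area measure on $K$ is a finite measure without atoms, so $\max_j|E_j|\to0$ as $\delta\to0$. Since $\eps$ is arbitrary, $x$ is diffuse for $f(S)$.
\end{proof}

Together with Theorem~\ref{criterion}, this gives the following result.

\begin{cor}\label{general}
If $X$ has type $2$ and $\Res(S)$ is dense in $X$, then $S$ has a dense $G_\delta$ set of cyclic vectors. The same is true of $f(S)$ for every $f$ as in Proposition~\ref{diffuse}.
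\end{cor}

\subsection{Hyponormal operators}

The existence of bounded local resolvents for the adjoint of a non-normal hyponormal operator goes back to Putnam \cite{Pu}; see also \cite{ClRo,Cl,MaPu}. The next proposition is an elaboration of this known fact. We prove it in full, in the generality that we need.

\begin{prop}\label{dense}
If $T$ is pure and is $M$-hyponormal or $p$-hyponormal, then $\Res(T^*)$ is dense in $H$.
\end{prop}
\begin{proof}
We first assume that $T$ is $M$-hyponormal. Let $D=T^*T-TT^*$ and $A_z=T-\bar z$, so that $A_z^*=T^*-z$. Since $A_zA_z^*\le M^2A_z^*A_z$, Douglas' factorization lemma \cite{Do} gives an operator $K_z$ with $\|K_z\|\le M$ and $A_z=A_z^*K_z$. Hence
\[D=A_z^*A_z-A_zA_z^*=(T^*-z)C_z,\qquad\text{where }C_z=A_z-K_zA_z^*,\]
and $\|C_z\|$ is locally bounded in $z$.

Let $\mathcal D$ be the subspace of those $x$ for which there is a locally bounded map $y:\C\to H$, not assumed to be measurable, with $(T^*-z)y(z)=x$ for all $z$. It contains $\operatorname{ran}D$ and it is invariant under $T^*$. It is also invariant under $T$, because
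\[Tx=(T^*-z)Ty(z)-Dy(z)=(T^*-z)(T-C_z)y(z).\]
Thus $\mathcal D^\perp$ reduces $T$ and is contained in $\ker D$. Since $T$ is pure, $\mathcal D$ is dense.

Let $x\in\mathcal D$ and let $y$ be as above. The continuous functions
\[k_n(z)=A_z(A_z^*A_z+1/n)^{-1}x=A_zA_z^*(A_zA_z^*+1/n)^{-1}y(z)\]
converge pointwise to the orthogonal projection $k(z)$ of $y(z)$ onto $(\ker A_z^*)^\perp$. The function $k$ is Borel and locally bounded, and $(T^*-z)k(z)=x$. Hence $\mathcal D\subset\Res(T^*)$.

We now assume that $T$ is $p$-hyponormal. By the L\"owner--Heinz inequality, we may suppose that $p\le1/2$. Since $\ker T\subset\ker T^*$ and $T$ is pure, $T$ is injective. In the polar decomposition $T=U|T|$, the operator $U$ is therefore an isometry, and $|T|^{1/2}$ is injective with dense range. Following Aluthge \cite{Al}, we consider $\widetilde T=|T|^{1/2}U|T|^{1/2}$.

Furuta's inequality \cite{Fu} implies that if $A\ge B\ge0$ and $r\ge1$, then
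\[(B^{r/2}A^rB^{r/2})^{\frac{1+r}{2r}}\ge B^{1+r}\quad\text{and}\quad A^{1+r}\ge(A^{r/2}B^rA^{r/2})^{\frac{1+r}{2r}}.\]
We take $A=|T|^{2p}$, $B=|T^*|^{2p}=U|T|^{2p}U^*$ and $r=1/(2p)$. The two operators in parentheses are then $U\widetilde T^*\widetilde TU^*$ and $\widetilde T\widetilde T^*$, and we get Aluthge's inequalities
\begin{equation}\label{aluthge}
(\widetilde T^*\widetilde T)^{p+1/2}\ge|T|^{2p+1}\ge(\widetilde T\widetilde T^*)^{p+1/2}.
\end{equation}

Let us check that $\widetilde T$ is pure. Let $E$ be a reducing subspace on which $\widetilde T$ is normal, and let $P$ be the orthogonal projection onto $E$. The outer terms of \eqref{aluthge} coincide on $E$, so all three do. Hence $P$ commutes with $|T|$, and $|T|^2=\widetilde T\widetilde T^*$ on $E$. From $P\widetilde T=\widetilde TP$ we get $|T|^{1/2}(PU-UP)|T|^{1/2}=0$, so $E$ reduces $U$ and $T$. On $E$ we also have
\[|T|^{1/2}(|T|-|T^*|)|T|^{1/2}=|T|^2-\widetilde T\widetilde T^*=0.\]
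Thus $T$ is normal on $E$, and $E=\{0\}$.

Finally, $T^*|T|^{1/2}=|T|^{1/2}\widetilde T^*$, so that $|T|^{1/2}\Res(\widetilde T^*)\subset\Res(T^*)$. The conclusion for $T$ therefore follows from the conclusion for $\widetilde T$. If $p=1/2$, then $\widetilde T$ is hyponormal by \eqref{aluthge} and the first part of the proof applies. If $p<1/2$, then $\widetilde T$ is $1/2$-hyponormal and we are in the preceding case.
\end{proof}

We can now answer Question~\ref{q1}.

\begin{theorem}\label{main}
Let $T\in L(H)$ be hyponormal, or more generally $M$-hyponormal or $p$-hyponormal. The following conditions are equivalent:
\begin{enumerate}[\upshape (1)]
\item $T$ is pure;
\item $T^*$ is diffuse;
\item there are polynomials $p_n$ such that $(p_n(T^*))$ is mixing;
\item $T^*\oplus T^*\oplus\cdots$ is cyclic on $\ell^2(H,\mathbb N)$;
\item $T^*\oplus T^*$ is cyclic.
\end{enumerate}
Under these conditions, $T^*$ has a dense $G_\delta$ set of cyclic vectors. So does $f(T^*)$ whenever $f$ is holomorphic near $\sigma(T^*)$ and nowhere locally constant.
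\end{theorem}
\begin{proof}
Propositions~\ref{dense} and~\ref{diffuse} give $(1)\Rightarrow(2)$, and Theorem~\ref{criterion} gives $(2)\Rightarrow(3)$. The last two assertions follow from Proposition~\ref{dense} and Corollary~\ref{general}.

$(3)\Rightarrow(4)$. Since finitely supported sequences are dense, $(p_n(T^*\oplus T^*\oplus\cdots))$ is mixing. We conclude by Baire's theorem, as in the proof of Theorem~\ref{criterion}.

$(4)\Rightarrow(5)$. We project a cyclic vector onto the first two coordinates.

$(5)\Rightarrow(1)$. If $T$ is not pure, the spectral theorem shows that $T^*$ has a direct summand $N_\mu$ with $\mu\neq0$, so $N_\mu\oplus N_\mu$ would be cyclic. However, the orbit of a non-zero pair $(u,v)$ lies in the closed subspace
\begin{equation}\label{obstruction}
\{(a,b):av=bu\ \ \mu\text{-almost everywhere}\},
\end{equation}
which does not contain $(\bar v,-\bar u)$.
\end{proof}

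The normal part is thus the only obstruction to the cyclicity of the adjoint.

\begin{cor}\label{mult}
Let $T\in L(H)$ be $M$-hyponormal or $p$-hyponormal, with normal part $N$. Then
\[m(T^*)=\max\{1,m(N)\},\]
where $m(N)=0$ if $T$ is pure. In particular, $T^*$ is cyclic if and only if $T$ is pure or $N$ is cyclic.
\end{cor}
\begin{proof}
We write $T=N\oplus T_0$ with $T_0$ pure or absent. Let $n\in\{0,1,\dots,\infty\}$ be the least number of summands in a decomposition of $N$ as an orthogonal sum of operators $N_\mu$. This number is the same for $N^*$. Any generating family for $N$ or $N^*$ yields such a decomposition, by taking successively the reducing subspaces that its vectors generate. Since each $N_\mu$ is cyclic, we get $m(N)=m(N^*)=n$. By projection, $m(T^*)\ge\max\{1,n\}$.

Conversely, if $1\le n<\infty$, we write
\[T^*\cong(N_{\mu_1}\oplus T_0^*)\oplus N_{\mu_2}\oplus\dots\oplus N_{\mu_n}.\]
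Each of these $n$ summands is cyclic by Theorems~\ref{main} and~\ref{criterion}, so $m(T^*)\le n$. The case $n=0$ is contained in Theorem~\ref{main}.
\end{proof}

\subsection{Counterexamples}

The number $2$ appears twice in Corollary~\ref{general}, as the type of the space and as the exponent of integrability. Neither can be lowered. The third example below completes our answer to Question~\ref{q2}.

\begin{prop}\label{sharp}\leavevmode
\begin{enumerate}[\upshape (1)]
\item There is a non-cyclic Hilbert space operator for which a dense set of vectors have a local resolvent belonging to $L^q_{\mathrm{loc}}$ for every $q<2$.
\item For $1\le p<2$, there is a non-cyclic operator $S$ on an $L^p$-space such that $\Res(S)$ is dense.
\item There is a pure dominant operator whose adjoint is not cyclic.
\end{enumerate}
\end{prop}
\begin{proof}
For (1) and (2), we consider the multiplication by the variable $w$ on $L^2(\mathbb T;\C^2)$ and on $L^p(\mathbb D,dA;\C^2)$ respectively. The subspaces \eqref{obstruction} show that these operators are not cyclic. For a bounded function $x$, we let $k(z)=x/(w-z)$. In the first case, with normalized arc length on $\mathbb T$, we have $\|k(z)\|\le\|x\|_\infty\big|1-|z|^2\big|^{-1/2}$ for $|z|\neq1$. In the second case, $k$ is bounded because $1/w\in L^p_{\mathrm{loc}}(dA)$.

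For (3), let $Be_n=2^{-|n|}e_{n-1}$ on $\ell^2(\mathbb Z)$ and $T=B\oplus B^*$. Shifts of this kind are standard examples of dominant operators (see \cite{StWa}). The operator $T$ is injective and quasinilpotent. It is therefore pure, and $T-z$ is invertible for $z\ne0$. Since
\[\operatorname{ran}B=\operatorname{ran}B^*=\Big\{y:\sum_n4^{|n|}|y_n|^2<\infty\Big\},\]
$T$ is dominant. We conclude by an observation attributed to Deddens. The bilinear form $[a,b]=\sum_na_nb_n$ satisfies $[B^*a,b]=[a,Bb]$. Hence the orbit of a non-zero pair $(u,v)$ under $T^*=B^*\oplus B$ is annihilated by the non-zero functional $(a,b)\mapsto[a,v]-[u,b]$.
\end{proof}

\section{Common cyclic vectors}\label{common}

By Theorem~\ref{main} and Baire's theorem, countably many of the operators $f(T^*)$ always have a common cyclic vector. To treat all polynomials, we need one random choice of branches that works for a number of polynomials growing like a power of $1/\delta$. This requires a rate of decay for the pieces.

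\begin{prop}\label{rate}
Let $S$ be an operator on a Hilbert space, $x\in\Res(S)$ and $\chi\in C_c^\infty(\C)$. For $\delta>0$, let $y_j^\delta=x_{\chi\cdot\psi(\cdot/\delta-j)}$ and $v_\delta=\sum_{j\in\G}\|y_j^\delta\|^2$. Then
\[\liminf_{\delta\to0}\,v_\delta\log(1/\delta)=0.\]
\end{prop}
\begin{proof}
It suffices to show that $\sum_{n\ge1}v_{2^{-n}}<\infty$. Let $g_{n,j}(z)=2^n(\db\psi)(2^nz-j)$. For $\delta=2^{-n}$, we have
\[\pi y_j^\delta=\int g_{n,j}\,\chi k\,dA+\int\psi(2^nz-j)\,\db\chi\,k\,dA.\]
By the Cauchy--Schwarz inequality, the squared norms of the second terms have a sum over $j$ which is $O(4^{-n})$.

For the first terms, we use the usual almost orthogonality argument from wavelet theory. Let $n\le n'$. The function $g_{n',j'}$ has integral $0$ and $L^1$-norm $O(2^{-n'})$, and the oscillation of $g_{n,j}$ on its support is $O(2^{2n-n'})$. Hence $\langle g_{n,j},g_{n',j'}\rangle=O(4^{n-n'})$. For given $j$, there are $O(4^{n'-n})$ indices $j'$ for which this product is non-zero, and for given $j'$ there are $O(1)$ such indices $j$. By Schur's test, the block $(n,n')$ of the Gram matrix has norm $O(2^{-|n-n'|})$. The Gram matrix is therefore bounded, and there is a constant $C$ such that
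\[\sum_{n,j}\Big|\int g_{n,j}\,h\,dA\Big|^2\le C\|h\|_{L^2}^2\quad\text{for all }h\in L^2(\C).\]
We apply this to each coordinate of $\chi k$ in an orthonormal basis and add the results.
\end{proof}

We will also use McDiarmid's inequality \cite{Mc}. It states that if $Z$ is a real function of finitely many independent variables, and if changing the $j$-th variable changes $Z$ by at most $c_j$, then $\mathbb P(Z\ge\E Z+t)\le\exp(-2t^2/\sum_jc_j^2)$ for $t>0$.

\begin{theorem}\label{wogen}
Let $S\in L(H)$ be such that $\Res(S)$ is dense. There is a residual set of vectors that are cyclic for $f(S)$ for every non-constant polynomial $f$. This applies to $S=T^*$ when $T$ is pure and is $M$-hyponormal or $p$-hyponormal.
\end{theorem}
\begin{proof}
Let $\F$ be a closed ball with rational center and radius in the space of coefficients $\C^{d+1}$, consisting of polynomials of degree exactly $d\ge1$. Let $B$ be an open disc with rational center and radius. We call $(\F,B)$ \emph{admissible} if there is a finite, possibly empty, union $\Gamma$ of disjoint closed discs such that, for every $f\in\F$, the critical values of $f$ lie in the interior of $\Gamma$ and $f(\overline B)\cap\Gamma=\emptyset$. If $f$ is non-constant and $f(z)$ is not a critical value of $f$, there is an admissible pair with $f\in\F$ and $z\in B$.

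\smallskip
\noindent\textbf{Claim.} \emph{Let $(\F,B)$ be admissible, $\eps>0$, and $y=x_\chi$ with $x\in\Res(S)$ and $\chi\in C_c^\infty(B)$. Then the set}
\[\mathcal O=\{w\in H:\operatorname{dist}(y,[w]_{f(S)})<\eps\text{ for all }f\in\F\}\]
\emph{is open and dense.}
\smallskip

We first deduce the theorem from the Claim. There are countably many admissible pairs and $H$ is separable. Hence, for $w$ in a residual set, $[w]_{f(S)}$ contains $x_\chi$ whenever $(\F,B)$ is admissible, $f\in\F$, $x\in\Res(S)$ and $\chi\in C_c^\infty(B)$. We fix such a vector $w$ and a non-constant polynomial $f$. Let $Z$ be the finite set of preimages of the critical values of $f$. By a partition of unity, $[w]_{f(S)}$ contains $x_\varphi$ for every $\varphi\in C_c^\infty(\C\setminus Z)$.

We take test functions $\chi_0$ and $\beta$ equal to $1$ near $\sigma(S)$ and near $0$ respectively, and we let
\[\varphi_t(z)=\chi_0(z)\Big(1-\sum_{a\in Z}\beta\Big(\frac{z-a}{t}\Big)\Big).\]
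For small $t>0$, this function vanishes near $Z$. As $t\to0$, the functions $\db(\chi_0-\varphi_t)$ stay bounded in $L^2$ and their supports shrink to $Z$. By the Cauchy--Schwarz inequality and \eqref{total}, $x_{\varphi_t}\to x$. Thus $[w]_{f(S)}$ contains $\Res(S)$, and $w$ is cyclic for $f(S)$.

We now prove the Claim. The set $\mathcal O$ is open because $\F$ is compact. Given $u\in\Res(S)$ and $\eps'>0$, we look for $w\in\mathcal O$ with $\|w-u\|<\eps'$. By Proposition~\ref{diffuse} and its proof, we have decompositions $u=\sum_ju_j$ and $y=\sum_jy_j$ at each scale $\delta$, where $y_j=y_j^\delta$ is as in Proposition~\ref{rate}. They satisfy $u_j,y_j\in X_S(\Delta(\delta j,\delta))$ and $\sum_j\|u_j\|^2\to0$. There is $R>0$ such that, for small $\delta$, we have $u_j=y_j=0$ when $|\delta j|>R$, and $y_j=0$ when $\delta j\notin B$. We may assume that $B\subset\Delta(0,R)$.

\smallskip
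\emph{Choice of the constants.} Let $\mathcal C$ be the compact set of all critical values of elements of $\F$. We choose $\rho>0$ such that the $3\rho$-neighbourhood of $\mathcal C$ lies in $\Gamma$ and $\operatorname{dist}(f(\overline B),\Gamma)>\rho$ for all $f\in\F$. Let $\Gamma'$ be the $2\rho$-neighbourhood of $\mathcal C$. By compactness, there are $c,L>0$ such that every $f\in\F$ satisfies $|f'|\le L$ on $\Delta(0,R+1)$, and $|f'(z)|\ge c$ whenever $\operatorname{dist}(f(z),\mathcal C)\ge\rho$. We set
\[r=(L+2)\delta,\qquad\ell=8d(L+2)/c,\qquad\kappa=(d+1)(2\ell+1)^2,\]
and we only consider $\delta<1$ so small that $4dr<\rho$. For $g\in\F$ and $\zeta\notin\Gamma'$, the polynomial $g$ has $d$ inverse branches on $\Delta(\zeta,\rho)$, and they are $1/c$-Lipschitz. Therefore the set
\begin{equation}\label{fibres}
I(g,\zeta)=\{j\in\G:|g(\delta j)-\zeta|\le4dr\}
\end{equation}
is a union of $d$ sets of diameter at most $\ell$.

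We also choose a set $\F_\delta\subset\F$ with $O(\delta^{-2d-2})$ elements such that each $f\in\F$ is within $\delta$ of some $g\in\F_\delta$, uniformly on $\Delta(0,R+1)$. For such $f$ and $g$, Proposition~\ref{runge}(3) gives
\begin{equation}\label{image}
u_j,y_j\in X_{f(S)}\big(\Delta(g(\delta j),r)\big)\quad\text{when }|\delta j|\le R.
\end{equation}

\smallskip
\emph{Choice of the branches.} Let $(\xi_j)_{j\in\G}$ be independent and uniform on $\{0,1,2\}$. For $s=1,2$, let $J_s$ be the set of $j$ such that $|\delta j|\le R$, $\xi_j=s$, and $\xi_{j'}=0$ whenever $0<|j'-j|\le\ell$. For $|\delta j|\le R$, the probability $q\ge3^{-\kappa}$ that $j\in J_s$ depends only on $\ell$. As in Proposition~\ref{select}, the vector $u'=q^{-1}\sum_{j\in J_1}u_j$ satisfies $\E\|u-u'\|^2\to0$ as $\delta\to0$.

For $g\in\F_\delta$ and $\delta j\in B$, we let
\[\mathcal N_g(j)=\{j'\in\G:|j'-j|\le\ell\}\cup I(g,g(\delta j)).\]
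By \eqref{fibres}, this set has at most $\kappa$ elements. Each $j'$ also belongs to at most $\kappa$ of these sets, since $j'\in I(g,g(\delta j))$ implies that $g(\delta j')\notin\Gamma'$ and $j\in I(g,g(\delta j'))$. We call $j$ \emph{$g$-isolated} if $\xi_j=2$ and $\xi_{j'}=0$ for all $j'\in\mathcal N_g(j)\setminus\{j\}$. Such an index belongs to $J_2$. This event has probability $q_{g,j}\ge3^{-\kappa}$, and we denote its indicator by $\eta_{g,j}$. Let
\[Z_g=\Big\|y-\sum_{j\ g\text{-isolated}}\frac{y_j}{q_{g,j}}\Big\|=\Big\|\sum_{\delta j\in B}\Big(1-\frac{\eta_{g,j}}{q_{g,j}}\Big)y_j\Big\|.\]

The coefficients in the last sum are centered and bounded by $3^\kappa$, and each of them is correlated with at most $\kappa^2$ of them. Hence $\E Z_g^2\le C_1v_\delta$, where $C_1=\kappa^29^\kappa$. Changing $\xi_{j'}$ changes $Z_g$ by at most
\[c_{j'}=3^\kappa\sum_{j:\,j'\in\mathcal N_g(j)}\|y_j\|,\]
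and $\sum_{j'}c_{j'}^2\le C_1v_\delta$ by the Cauchy--Schwarz inequality. We may assume that $y\neq0$, so that $v_\delta>0$. When $C_1v_\delta<\eps^2/4$, McDiarmid's inequality gives
\[\mathbb P\big(Z_g\ge\eps\text{ for some }g\in\F_\delta\big)=O\Big(\delta^{-2d-2}\exp\Big(-\frac{\eps^2}{2C_1v_\delta}\Big)\Big).\]
By Proposition~\ref{rate}, this tends to $0$ along a sequence of values of $\delta$ tending to $0$. We can therefore fix $\delta$ and an outcome for which $\|u-u'\|<\eps'$ and $Z_g<\eps$ for all $g\in\F_\delta$. We let
\[w=u'+t\sum_{j\in J_2}y_j,\]
where $t>0$ is so small that $\|w-u\|<\eps'$.

\smallskip
\emph{Separation of the isolated branches.} Let $f\in\F$ and let $g\in\F_\delta$ satisfy \eqref{image}. Since $Z_g<\eps$, it remains to show that $y_j\in[w]_{f(S)}$ for each $g$-isolated index $j$. We write $\Delta_{j'}=\Delta(g(\delta j'),r)$, and we let $K$ be the union of these discs over $j'\in(J_1\cup J_2)\setminus\{j\}$. By Proposition~\ref{runge}(1) applied to $f(S)$, it is enough to see that $\Delta_j$ lies in the unbounded component of $\C\setminus K$. By Janiszewski's theorem, this holds if each component $K'$ of $K$ is contained in a closed disc disjoint from $\Delta_j$.

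If all the discs forming $K'$ have their centers in $\Gamma'$, then $K'\subset\Gamma$. Being connected, $K'$ lies in one of the discs of $\Gamma$, and this disc does not meet $\Delta_j$.

Otherwise, one of the centers $\zeta$ lies outside $\Gamma'$. Distinct elements of $J_1\cup J_2$ are at distance greater than $\ell$, so $I(g,\zeta)$ contains at most $d$ of them. If more than $d$ indices contributed to $K'$, we could find $d+1$ of them whose discs have a connected union and include a disc centered at $\zeta$. Their centers would all be within $2dr$ of $\zeta$, which is impossible. Hence $K'\subset\Delta(\zeta,2dr)$. Since $j$ is $g$-isolated, we have $|\zeta-g(\delta j)|>4dr$, so this disc does not meet $\Delta_j$.

This proves that $w\in\mathcal O$, and the Claim follows. The last assertion of the theorem is given by Proposition~\ref{dense}.
\end{proof}

\begin{remark}
For the unilateral shift, Wogen's theorem \cite{Wo} covers all non-constant bounded analytic symbols. Theorem~\ref{wogen} holds for every pure hyponormal operator but only covers polynomials, because its proof uses that $\F$ is finite-dimensional. We do not know whether all the operators $f(T^*)$ of Theorem~\ref{main} have a common cyclic vector.
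\end{remark}

\begin{thebibliography}{99}

\bibitem{Al} A. Aluthge, \emph{On $p$-hyponormal operators for $0<p<1$}, Integral Equations Operator Theory \textbf{13} (1990), 307--315.

\bibitem{Br} J. Bram, \emph{Subnormal operators}, Duke Math. J. \textbf{22} (1955), 75--94.

\bibitem{Cl} K. F. Clancey, \emph{Seminormal operators}, Lecture Notes in Math. 742, Springer, 1979.

\bibitem{ClRo} K. F. Clancey and D. D. Rogers, \emph{Cyclic vectors and seminormal operators}, Indiana Univ. Math. J. \textbf{27} (1978), 689--696.

\bibitem{Do} R. G. Douglas, \emph{On majorization, factorization, and range inclusion of operators on Hilbert space}, Proc. Amer. Math. Soc. \textbf{17} (1966), 413--415.

\bibitem{Fe} N. S. Feldman, \emph{Pure subnormal operators have cyclic adjoints}, J. Funct. Anal. \textbf{162} (1999), 379--399.

\bibitem{FMM} N. S. Feldman, V. G. Miller and T. L. Miller, \emph{Hypercyclic and supercyclic cohyponormal operators}, Acta Sci. Math. (Szeged) \textbf{68} (2002), 303--328.

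\bibitem{Fu} T. Furuta, \emph{$A\ge B\ge0$ assures $(B^rA^pB^r)^{1/q}\ge B^{(p+2r)/q}$ for $r\ge0$, $p\ge0$, $q\ge1$ with $(1+2r)q\ge p+2r$}, Proc. Amer. Math. Soc. \textbf{101} (1987), 85--88.

\bibitem{GrPe} K.-G. Grosse-Erdmann and A. Peris, \emph{Linear chaos}, Universitext, Springer, 2011.

\bibitem{MaPu} M. Martin and M. Putinar, \emph{Lectures on hyponormal operators}, Oper. Theory Adv. Appl. 39, Birkh\"auser, 1989.

\bibitem{Ma} P. Mattila, \emph{Geometry of sets and measures in Euclidean spaces}, Cambridge University Press, 1995.

\bibitem{Mc} C. McDiarmid, \emph{On the method of bounded differences}, Surveys in combinatorics, London Math. Soc. Lecture Note Ser. 141, Cambridge University Press, 1989, 148--188.

\bibitem{MePa} Q. Menet and D. Papathanasiou, \emph{Dynamics of weighted shifts on $\ell^p$-sums and $c_0$-sums}, arXiv preprint, 2024.

\bibitem{Pi} G. Pisier, \emph{Remarques sur un r\'esultat non publi\'e de B. Maurey}, S\'eminaire d'Analyse Fonctionnelle 1980--1981, \'Ecole Polytechnique, Exp. No. V.

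\bibitem{Pu} C. R. Putnam, \emph{Resolvent vectors, invariant subspaces, and sets of zero capacity}, Math. Ann. \textbf{205} (1973), 165--171.

\bibitem{StWa} J. G. Stampfli and B. L. Wadhwa, \emph{On dominant operators}, Monatsh. Math. \textbf{84} (1977), 143--153.

\bibitem{Vi} A. G. Vitushkin, \emph{The analytic capacity of sets in problems of approximation theory}, Russian Math. Surveys \textbf{22} (1967), no.~6, 139--200.

\bibitem{Wo} W. R. Wogen, \emph{On some operators with cyclic vectors}, Indiana Univ. Math. J. \textbf{27} (1978), 163--171.

\end{thebibliography}

\end{document}
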